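\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\eps}{\epsilon}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Proof}{\noindent\textbf{Proof. }}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}

\begin{document}

\begin{center}
{\bf\Large Pfaffian and Poisson limits for one dimensional two-species annihilation}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Brownian particles of two types move on the line, and opposite types annihilate on contact. For initial conditions with equal densities and a finite range of dependence we show that the density has exactly three possible decay laws: $t^{-1/4}$, $t^{-1/2}$ and $t^{-1/2}/\log t$. The last two occur for locally neutral initial conditions, and the mean polarization modulo one decides between them. In the logarithmic case the survivors form a Poisson gas of dipoles and the amplitude is independent of the initial condition. For equal diffusivities this amplitude is an elliptic integral, and in the $t^{-1/2}$ case the survivors converge to a Pfaffian point process.
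\end{abstract}

\section{Introduction and statement of main results}\label{s1}

The reaction $A+B\to0$ is a standard example of the failure of mean field kinetics. On the line, particles placed independently segregate by type and their density decays like $t^{-1/4}$ \cite{OZ,TW,BL}. If instead the types alternate and diffuse at the same rate, the system reduces to $A+A\to0$. Its density decays like $t^{-1/2}$, and Tribe and Zaboronski \cite{TZ} found that its correlations are Pfaffian.

Between these cases lie the locally neutral initial conditions, which arise whenever the particles are created in pairs. Their charge fluctuations are too small to cause segregation. But neighbouring particles can now meet without reacting, so the Pfaffian formulae do not apply. In this paper we find the long time behaviour of these systems.

Particles of type $A$ have charge $+1$ and move as Brownian motions of variance $\alpha>0$ per unit time. Particles of type $B$ have charge $-1$ and variance $\beta>0$. We fix the unit of time by $\alpha+\beta=2$. The motions are independent, like charges ignore each other, and two opposite charges disappear when they meet. Write $\mu_t$ for the signed measure of the charges and $N_t=|\mu_t|$ for the particle count. We assume throughout:
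\begin{quote}
(H) The law of $\mu_0$ is invariant under integer translations. For some integer $r_0$ and all $x$, the restrictions of $\mu_0$ to $(-\infty,x]$ and $(x+r_0,\infty)$ are independent. Moreover $E\mu_0([0,1))=0$ and $0<E[N_0([0,1))^4]<\infty$.
\end{quote}
We then translate $\mu_0$ by an independent uniform variable $U\in[0,1)$. This makes the system stationary and ergodic in space, and has no effect on large scales. Put
\[
\rho(t)=EN_t([0,1)),\qquad \sigma^2=\lim_{x\to\infty}x^{-1}E[\mu_0((0,x])^2].
\]

A \emph{height function} is an integer valued function with $h_t(y)-h_t(x)=\mu_t((x,y])$, whose value at $x$ changes only when particles cross $x$. When $\sigma=0$ there is a stationary choice of $h_0$, unique up to adding an integer (section \ref{s4.2}). We normalize it so that
\[
\vartheta=Eh_0(0)\in[0,1),
\]
and call $\vartheta$ the \emph{polarization}.

\begin{Theorem}\label{T1}
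Assume (H). As $t\to\infty$ the following hold.
\begin{itemize}
\item[(i)] If $\sigma>0$ then $\rho(t)\asymp t^{-1/4}$.
\item[(ii)] If $\sigma=0$ and $\vartheta\ne0$ then $\rho(t)\asymp t^{-1/2}$. If also $\alpha=\beta$ then
$\rho(t)\sim2\vartheta(1-\vartheta)/\sqrt{\pi t}$.
\item[(iii)] If $\sigma=0$ and $\vartheta=0$ then
\[
\rho(t)\sim\frac{4K}{\sqrt{\pi t}\,\log t},
\]
where $K\in(0,\infty)$ depends only on $\alpha$ and $\beta$. For $\alpha=\beta$,
\begin{equation}\label{Kvalue}
K=\int_0^{\pi/2}\frac{d\phi}{\sqrt{1-\frac34\sin^2\phi}}=2.1565\ldots
\end{equation}
\end{itemize}
\end{Theorem}

Part (i) is the classical regime, included to complete the list. For an example of the other two, place an $A$ at each point of a Poisson process of rate $\nu$, and a $B$ at an independent bounded displacement $\zeta\neq0$ from it. Then $\sigma=0$ and $\vartheta=\nu E\zeta$ modulo one. Pairs with no preferred orientation therefore obey (iii), with an amplitude that forgets both $\nu$ and the law of $\zeta$. The equally spaced periodic pattern $A^nB^nA^nB^n\ldots$ has $\vartheta=0$ for even $n$ and $\vartheta=1/2$ for odd $n$.

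The two neutral regimes have different spatial structures. Let
\[
F(x)=\pi^{-1/2}\int_x^\infty e^{-z^2/4}dz,\qquad G=1-4\vartheta(1-\vartheta)(1-F),
\]
and let $\xi_\vartheta$ be the Pfaffian point process with kernel
\[
\frac12\begin{pmatrix}-G''(y-x)&-G'(y-x)\\ G'(y-x)&\sgn(y-x)G(|y-x|)\end{pmatrix}.
\]
This is the time one marginal of an entrance law for single species annihilating Brownian motions \cite{HOV,TZ2}. The process $\xi_{1/2}$ corresponds to the maximal entrance law. Up to a dilation by $\sqrt2$, it is the bulk limit of the real eigenvalues of the real Ginibre ensemble \cite{TZ}.

The positive and negative \emph{islands} of a height function $h$ are the connected components of the sets $\{h\ge k\}$ and $\{h\le-k\}$, for $k\ge1$. Each island has an $A$ at one end and a $B$ at the other.

\begin{Theorem}\label{T2}
Assume (H) and $\sigma=0$. The following limits hold in law as $t\to\infty$, and the intensities also converge.
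\begin{itemize}
\item[(i)] If $\vartheta\ne0$ and $\alpha=\beta$, the particle positions divided by $\sqrt t$ converge to $\xi_\vartheta$.
\item[(ii)] If $\vartheta=0$, the left ends of the islands of $h_t$, divided by $\sqrt t\log t$, converge to a Poisson process of rate $2K/\sqrt\pi$. Their signs, and their lengths divided by $\sqrt t$, converge jointly to independent marks. The signs are uniform and the lengths have density $\frac y2e^{-y^2/4}$ on $(0,\infty)$.
\end{itemize}
\end{Theorem}

The neutral cases of both theorems rest on the following result, which says that the height becomes as flat as its mean allows.

\begin{Theorem}\label{T3}
Assume (H) and $\sigma=0$.
\begin{itemize}
\item[(i)] $E|h_t(0)-k|\to|\vartheta-k|$ for every integer $k$.
\item[(ii)] If $\vartheta=0$ then $Eh_t^+(0)=Eh_t^-(0)\sim K/\log t$.
\end{itemize}
\end{Theorem}

The logarithm arises as follows. Islands of the same sign merge without changing their total length. Two small islands of opposite signs, with lengths $\ell,\ell'$ and at distance $D$, destroy an expected length of order $\ell\ell'/D$. Integrating over $D\le\sqrt t$ suggests that $p(t)=Eh_t^+(0)$ satisfies
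\begin{equation}\label{ode}
\frac{dp}{d\log t}\approx-\frac{p^2}{K}.
\end{equation}
We prove a discrete form of (\ref{ode}). The constant comes from a harmonic function of four particle positions. For $\alpha=\beta$ its gradient parametrizes a piece of a minimal surface of Schwarz, which is the source of the elliptic integral.

\subsection{Relation to simulations and earlier results}

Bramson and Lebowitz \cite{BL} proved the $t^{-1/4}$ law for random walks with equal jump rates and Poisson initial conditions. Bounds for unequal rates, with independent initial conditions, are in \cite{CRS,JJLS}. We know of no earlier rigorous determination of the decay for neutral initial conditions on the line, other than alternating ones.

\'Odor and Menyh\'ard \cite{OM} simulated a lattice counterpart of our system with heights in $\{-1,0,1\}$, and reported decay exponents above $1/2$ that vary with the initial density. Majumdar, Dean and Grassberger \cite{MDG} predicted the decay $t^{-1/2}/\log t$ for a related constrained Ising chain, using an independent interval approximation. The closest work is that of Dandekar \cite{D}. By the same approximation and by simulation, he predicted that the lattice reaction with exclusion, started from $A^nB^n\ldots$, decays like $t^{-1/2}/\log t$ for even $n$ and like $t^{-1/2}$ for odd $n$. Theorem \ref{T1} proves this prediction for Brownian particles, extends it to all initial conditions satisfying (H) and to unequal diffusivities, and gives exact amplitudes. We do not treat the lattice models.

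The data of \cite{OM} give a heuristic check on (\ref{Kvalue}). Started from $p_0$, equation (\ref{ode}) yields the local decay exponent $\frac12+(K/p_0+\log(t/t_0))^{-1}$. With the single fitted value $\log(t/t_0)=15$ the comparison is:
\[
\begin{array}{l|ccccc}
p_0&0.05&0.10&0.15&0.20&0.30\\ \hline
\mbox{from (\ref{ode})}&0.517&0.527&0.534&0.539&0.545\\
\mbox{measured}&0.517&0.528&0.534&0.537&0.540
\end{array}
\]

The coupling in section \ref{s2.2} is a Brownian version of the tracer coupling of \cite{CRS}. Deriving a rate equation from a two-body problem follows the spirit of van den Berg and Kesten \cite{vdBK}, though here the two bodies are islands.

\section{Some facts for one-dimensional two-species systems}\label{s2}

\noindent\textbf{Notation. }
Constants $c,C>0$ may depend on $\alpha,\beta$ and the initial law. We write $\|\cdot\|$ for the $L^1(\R)$ norm and $E_h$ for expectation when the initial height is $h$. A height function is \emph{finite} if it has compact support. In that case $n(h)$ is its number of islands. There are then $2n(h)$ particles, and the islands have total length $\|h\|$. In a restriction $h1_W$ the interval $W$ is half open.

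\subsection{Finite and infinite systems}\label{s2.1}

For a finite system, $\int h_t\,dx$ is the sum of the $B$ positions minus the sum of the $A$ positions, so it is a martingale. We define the \emph{loss} by time $T$ to be
\begin{equation}\label{loss}
\Lambda_T(h)=\|h^+\|-E_h\|h_T^+\|=\|h^-\|-E_h\|h_T^-\|.
\end{equation}
Clearly $\Lambda_T(h)\le\min(\|h^+\|,\|h^-\|)$.

A system can also be started from any height function with $N_0([-m,m])=O(m)$. On bounded sets of space and time it agrees with the system started from $h_01_{[-m,m)}$ with probability tending to one, and heights and particle counts converge in $L^1$. Details are in section \ref{s4.1}.

\subsection{The tracer coupling}\label{s2.2}

\begin{Lemma}\label{tracer}
Let $h,h'$ be finite, $t>0$ and $W\subseteq\R$ closed. Put
\[
\Delta=\int|h(y)-h'(y)|\,e^{-c\,\mathrm{dist}(y,W)^2/t}\,dy.
\]
The systems started from $h$ and $h'$ can be coupled so that the order $h\le h'$, if it holds, is preserved, and
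\begin{itemize}
\item[(a)] $E\int_W|h_t-h_t'|\,dx\le C\Delta$;
\item[(b)] $P[h_t\ne h'_t\mbox{ somewhere on }W]+E|N_t(W)-N'_t(W)|\le Ct^{-1/2}\Delta$;
\item[(c)] if $h=h'$ within distance $\sqrt t$ of $W$, the probability that $h_r\neq h_r'$ somewhere on $W$ for some $r\le t$ is at most $Ct^{-1/2}\Delta$.
\end{itemize}
\end{Lemma}

\Proof
Suppose first that $h'=h+1_{[a,b)}$ with $\ell=b-a\le\sqrt t$. The configurations differ by one particle at $a$ and one at $b$. Match all the other particles in pairs and let matched particles move together. If an unmatched particle annihilates a matched one, the twin of the latter becomes unmatched. The positions $a_r,b_r$ of the two unmatched particles are then orthogonal continuous martingales with variance rates in $\{\alpha,\beta\}$.

When they meet, the two configurations coincide. We then keep them equal and freeze $a_r=b_r$. Thus $h_r'-h_r=1_{[a_r,b_r)}$. The length $\ell_r=b_r-a_r$ is a time changed Brownian motion absorbed at zero, so $E\ell_t=\ell$ and $P[\ell_t>0]\le C\ell t^{-1/2}$.

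To localize these bounds, translate so that $b_0=0$. For $\kappa>0$ put
\[
\Psi(a,b)=e^{\kappa b}\omega(\kappa(b-a))+(e^{\kappa b}-1-\kappa b),\qquad\omega(x)=x+1-e^{-3x}.
\]
Both terms are non-negative for $a\le b$. For $x\ge0$ we have $x\le\omega\le4x$, $\omega''<0$ and $2\omega'+\omega''\le3\omega-1$. Hence $\Psi_{aa}\le0$ and $\Psi_{bb}\le4\kappa^2\Psi$. So $e^{-4\kappa^2r}\Psi(a_r,b_r)$ is a supermartingale with initial value at most $4\kappa\ell$.

For $d\ge\sqrt t$ choose $\kappa=d/8t$. The first term of $\Psi$, and the maximal inequality applied with the second, give
\[
E[\ell_t;\,b_t\ge d]\le C\ell e^{-cd^2/t},\qquad
P\Big[\sup_{r\le t}b_r\ge d\Big]\le C\ell t^{-1/2}e^{-cd^2/t}.
\]
The same bounds hold for leftward displacements of $a_r$. This proves the lemma in the present case.

In general, join $h$ to $h'$ by a finite chain of steps $\pm1_{I_j}$ with $|I_j|\le\sqrt t$ and $\sum_j1_{I_j}=|h-h'|$. Glue the couplings together and add the bounds.
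\qed

For bounded $W$, parts (a) and (b) compare $E\int_Wf(h_t)dx$ for Lipschitz $f$, the mean $EN_t(W)$, and the law of $h_t|_W$ in total variation. By section \ref{s2.1} these comparisons remain valid for infinite $h$ and $h'$.

\subsection{Dipoles}\label{s2.3}

\begin{Lemma}\label{dipole}
Let $h$ be finite.
\begin{itemize}
\item[(a)] With $n=n(h_t)$, we have $E_h[n(n-1)\cdots(n-k+1)]\le(\|h\|/\sqrt{\pi t})^k$ for $k\ge1$.
\item[(b)] Let $g_t$ and $-g_t'$ be independent systems started from $h^+$ and $-h^-$. If $\Phi\ge0$ is measurable and increasing in each argument, then $E_h\Phi(h_t^+,h_t^-)\le E\Phi(g_t,g_t')$.
\end{itemize}
\end{Lemma}

\Proof
Pair the two ends of each initial island to form a dipole. Dipole $i$ has an $A$ at $a_i$, a $B$ at $b_i$, and signed length $x_i=b_i-a_i$. If $a_i$ meets $b_i$, the dipole dies. If $a_i$ meets $b_j$ with $j\ne i$, pair the remaining particles $a_j,b_i$. The new dipole has signed length $x_i+x_j$. Between annihilations the $x_i$ are independent Brownian motions of variance $2$.

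(a) Let $\phi_r(x)=1-F(|x|/\sqrt{t-r})$, the probability that such a motion avoids zero for a time $t-r$. The sum of $\phi_r(x_{i_1})\cdots\phi_r(x_{i_k})$ over $k$-tuples of distinct dipoles is a martingale between annihilations. It cannot increase at an annihilation, because $\phi_r(x+y)\le\phi_r(x)+\phi_r(y)$. It tends to $n(n-1)\cdots(n-k+1)$ as $r\uparrow t$. Finally $\phi_0(x)\le|x|/\sqrt{\pi t}$.

(b) Let $H_r(x)$ and $H'_r(x)$ count the positive and the negative dipoles covering $x$. Then $h_r=H_r-H'_r$, so $h_r^+\le H_r$ and $h_r^-\le H'_r$. Until the first annihilation between dipoles of opposite signs, $H$ and $-H'$ evolve as independent systems. At such an annihilation one dipole contains the other, and both $H$ and $H'$ drop by the indicator of the shorter one.

By the monotonicity in Lemma \ref{tracer}, this drop can only lower the expected final value of $\Phi$ under independent evolutions. Apply the strong Markov property at each of the finitely many drops.
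\qed

Since $g_t$ and $g_t'$ are non-negative, $E\|g_t\|=\|h^+\|$ and $E\|g'_t\|=\|h^-\|$. In (b) take first $\Phi=\|g\|\,\|g'\|$ and then $\Phi=\int(g+g'-1_{\{g>0,\,g'>0\}})dx$. This gives
\begin{gather}
E_h\big[\|h_t^+\|\,\|h_t^-\|\big]\le\|h^+\|\,\|h^-\|,\label{product}\\
2\Lambda_t(h)\ge\int P[g_t(x)>0]\,P[g'_t(x)>0]\,dx\ge0.\label{overlap}
\end{gather}

\subsection{Stationary systems}\label{s2.4}

In this subsection $\sigma=0$. Let $h^m$ be the system started from $h_s1_{[-m,m)}$. Use Lemma \ref{tracer} to compare it with the full system on $[-m,m]$, and with the empty system outside. For fixed $s,u$ and Lipschitz $f$ with $f(0)=0$ we obtain, as $m\to\infty$,
\begin{equation}\label{transfer}
\frac1{2m}E\int f(h^m_u)\,dx\to Ef(h_{s+u}(0)),\qquad\frac1{2m}E[2n(h_u^m)]\to\rho(s+u).
\end{equation}
Thus $Eh_t(0)=\vartheta$ for all $t$. Applying (\ref{overlap}) and (\ref{transfer}) to $h-k$ shows that $E(h_t(0)-k)^\pm$ is non-increasing for each integer $k$. Hence $Eh_t(0)^4\le Eh_0(0)^4<\infty$. Lemma \ref{dipole}(a) gives
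\begin{equation}\label{rhobound}
\rho(t)\le\frac{2E|h_s(0)|}{\sqrt{\pi(t-s)}}\qquad\mbox{for }0\le s<t.
\end{equation}

The \emph{pattern} of $h$ in a compact interval, possibly a single point, is the list of the successive values of $h$ there, together with the distances between consecutive particles.

\begin{Lemma}\label{mixing}
Let $t\ge1$.
\begin{itemize}
\item[(a)] The joint law of the patterns of $h_t$ in $k$ intervals at mutual distances at least $L\sqrt t$ is within $Ck(e^{-cL^2}+t^{-1/2})$, in total variation, of the product of its marginals.
\item[(b)] If $Y$ is the average of $|h_t|$ over an interval of length $\ell\ge1$, then $\Var Y\le C(E|h_t(0)|)^{1/2}\sqrt t/\ell$.
\end{itemize}
\end{Lemma}

\Proof
(a) We may suppose that $L$ is large. Condition on $U$, so that $h_0$ has a finite range of dependence. Put $d=L\sqrt t/4$, and suppose that each interval lies to the left of $-2d$ or to the right of $2d$. By approximation we may replace $h_0$ by $h_01_{[-m,m)}$.

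By Lemma \ref{tracer}(b), setting $h_0$ to zero on $[-d,d)$ changes the law of the patterns by at most $Ce^{-cL^2}$. The two remaining pieces of $h_0$ are independent. Let them evolve independently. By Lemma \ref{tracer}(c), with $h'=0$, neither reaches the origin by time $t$, except with probability $Ce^{-cL^2}$. Off this event the full evolution is the sum of the two. Splitting off one interval at a time gives the bound $Cke^{-cL^2}$ conditionally on $U$.

A translation by less than one alters a pattern only if a particle lies within distance one of an endpoint. By (\ref{rhobound}) the conditional marginals therefore vary with $U$ by at most $Ct^{-1/2}$.

(b) The conditional bound just proved and the fourth moment bound show that the conditional covariance of $|h_t(0)|$ and $|h_t(x)|$ has mean absolute value at most $Ce^{-cx^2/t}$. By H\"older's inequality this mean is also at most $Eh_t(0)^2\le C(E|h_t(0)|)^{2/3}$. Take the geometric mean of these bounds with weights $1/4$ and $3/4$, and integrate in $x$. Finally $|E[Y|U]-EY|\le2E|h_t(0)|/\ell$ by periodicity.
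\qed

\section{Proofs}\label{s3}

\subsection{The loss for two islands}\label{s3.1}

\begin{Lemma}\label{two}
There are constants $\gamma_+,\gamma_->0$, depending only on $\alpha$ and $\beta$, with the following property. Let $h=1_I-1_J$, where $I,J$ are disjoint intervals of lengths $\ell,\ell'$ and $I\cup J$ has diameter $D$. Let $\gamma=\gamma_+$ if $J$ is to the right of $I$, and $\gamma=\gamma_-$ otherwise. Then
\begin{gather}
\Big|\frac{\Lambda_T(h)}{\ell\ell'}-\frac\gamma D\Big|\le C\Big(\frac{\ell+\ell'}{D^2}+\frac1{\sqrt T}\Big),\label{near}\\
\frac{\Lambda_T(h)}{\ell\ell'}\le\frac{C\sqrt T}{D^2}\qquad\mbox{if }\ell+\ell'\le D/2.\label{far}
\end{gather}
\end{Lemma}

\Proof
Take $I=[a,b)$ and $J=[b',a')$ with $b\le b'$. The other order is obtained by exchanging $\alpha$ and $\beta$. The coordinates
\[
x=b-a,\qquad y=a'-b',\qquad z=\tfrac12(\beta a'+\alpha b')-\tfrac12(\beta a+\alpha b)
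\]
move as independent Brownian motions, with variances $2,2,\alpha\beta$, until the first annihilation. Also $b'-b=z-\frac\beta2(x+y)$.

The Markov property gives $\Lambda_{T+S}(h)=\Lambda_T(h)+E_h\Lambda_S(h_T)$. So $\Lambda_T$ increases to a limit $u$, and $u(h)=\Lambda_T(h)+E_hu(h_T)$. By (\ref{loss}) and (\ref{overlap}), $0<u(h)\le\min(\ell,\ell')$.

After an annihilation only one island remains, and $u$ vanishes. Before an annihilation, neither $x$ nor $y$ has hit zero, and $u(h_T)\le x_T$. By independence,
\begin{equation}\label{tail}
0\le u(h)-\Lambda_T(h)\le\ell\ell'/\sqrt{\pi T}.
\end{equation}

Until $b$ meets $b'$, the process $\|h_t^+\|$ is a martingale. By the strong Markov property, $u$ therefore has the mean value property in $\{x,y>0,\ z>\frac\beta2(x+y)\}$. So it is harmonic there for $\partial_x^2+\partial_y^2+\frac{\alpha\beta}2\partial_z^2$. It vanishes continuously on $x=0$ and on $y=0$, and by scaling it is homogeneous of degree one.

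Odd reflection in $x$ and $y$ extends $u$ harmonically to the pyramid $z>\frac\beta2(|x|+|y|)$. There $u=xyv$, where $v$ is analytic, non-negative, even in $x$ and $y$, and homogeneous of degree $-1$. If $x$ and $y$ are read as radial coordinates in two copies of $\R^3$, then $v$ is harmonic in seven variables. The maximum principle gives $\gamma_+:=v(0,0,1)>0$.

The configurations with $D=1$ and $\ell+\ell'\le1/2$ lie in a compact subset of the pyramid. Hence
\begin{equation}\label{uest}
\Big|\frac{u}{\ell\ell'}-\frac{\gamma_+}D\Big|\le\frac{C(\ell+\ell')}{D^2}
\end{equation}
when $\ell+\ell'\le D/2$. Otherwise (\ref{uest}) follows from $u\le\min(\ell,\ell')\le4\ell\ell'/D$. Together with (\ref{tail}) this proves (\ref{near}).

For (\ref{far}), let $\tau$ be the first time that $x$ or $y$ vanishes, or that one of $x,y,z$ has moved by $D/10$. Until then $b'-b\ge D/5$. So, by (\ref{uest}),
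\[
\Lambda_T(h)\le E[u(h_\tau);\tau\le T]\le\frac CDE[x_\tau y_\tau;\tau\le T]=\frac{C\ell\ell'}D\hat P[\tau\le T].
\]
Under $\hat P$ the coordinates $x,y$ are three-dimensional Bessel processes and the law of $z$ is unchanged. Thus $\hat P[\tau\le T]\le\min(1,CT/D^2)\le C\sqrt T/D$.
\qed

We now define the constant in the theorems by
\[
K=2/(\gamma_++\gamma_-).
\]
Its value for $\alpha=\beta$ is computed in section \ref{s4.3}.

\subsection{Proof of Theorem \ref{T3}, the flattening of the height}\label{s3.2}

For part (i), replace $h$ by $h-k$. We must show that one of the non-increasing functions $Eh_s^\pm(0)$ tends to zero. If neither does, the moment bound gives $\eta>0$ with $P[\pm h_s(0)>0]\ge2\eta$ for all $s$. By (\ref{rhobound}) there is $\delta>0$ such that $\pm h_s>0$ throughout a given interval of length $\delta\sqrt s$ with probability at least $\eta$.

By Lemma \ref{mixing}(a) we can fix $L$ so that, for large $s$ and all $x$, the event
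\[
h_s>0\mbox{ on }x+\sqrt s\,[0,\delta],\qquad h_s<0\mbox{ on }x+\sqrt s\,[L,L+\delta]
\]
has probability at least $\eta^2/2$. Apply (\ref{overlap}) to $h_s1_{[-m,m)}$ with $t=s$. When this event occurs inside $[-m,m)$, monotonicity and scaling bound the integrand at $x$ below by a constant independent of $s$. So (\ref{transfer}) gives $Eh_s^+(0)-Eh_{2s}^+(0)\ge c$ for all large $s$. This is impossible, and (i) follows.

For the rest of this subsection $\vartheta=0$ and $p(t)=Eh_t^\pm(0)$, so that $p(t)\downarrow0$. Given $t$, write $g(x)=h_t(x\sqrt t)$. The decrease of $p$ can be read from finite windows:
\begin{equation}\label{window}
R\,[p(t)-p((1+T)t)]=E\Lambda_T(g1_{[0,2R)})-E\Lambda_T(g1_{[0,R)})+O\big(\sqrt Te^{-cR^2/T}\big).
\end{equation}
To see this, start a system from $g1_{[0,2R)}$ and split its expected positive mass at time $T$ at the points $R/2$ and $3R/2$. By Lemma \ref{tracer}(a), in the three parts we may replace the initial condition by $g1_{[0,R)}$, $g$ and $g1_{[R,2R)}$ respectively, with the stated error. The middle part is then $Rp((1+T)t)$. By stationarity the outer parts add up to the whole expected positive mass of the system started from $g1_{[0,R)}$. This gives (\ref{window}).

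We next show that $g$ is a dilute gas of short islands. Let $\eps$ be small, and suppose that
\begin{equation}\label{hyp}
s:=\eps^{12}t\ge1,\qquad p(s)\le\eps.
\end{equation}
Put $L=(\log(1/\eps))^{2/3}$ and $R=\eps^{-1/10}$. Note that $e^{-cL^2}$ is smaller than every power of $\eps$, and that $t^{-1/2}\le\eps^6$.

\begin{Lemma}\label{sparse}
Assume (\ref{hyp}), let $W$ be an interval with $L\le|W|\le2R$, and put $q(r)=P[g(0)>0>g(r)]$. Then
\begin{itemize}
\item[(a)] $P[n(g1_W)\ge k]\le C(|W|\eps)^k$ for $k=2,3$;
\item[(b)] $P[g1_W\mbox{ has an island of length at least }L]\le C|W|\eps^3$;
\item[(c)] $P[\pm g(0)>0]=p(t)+O(\eps^{5/4})$;
\item[(d)] $\int_{-L}^Lq(r)\,dr\le CL\eps^2$, and $q(r)=p(t)^2+O(\eps^{9/4})$ for $|r|\ge L$.
\end{itemize}
\end{Lemma}

\Proof
Let $W'$ be the $L$-neighbourhood of $W$, and let $Y$ be the average of $|h_s|$ over $\sqrt t\,W'$. Then $EY\le2\eps$, and $\Var Y\le C\eps^6$ by Lemma \ref{mixing}(b). So $P[Y>3\eps]\le C\eps^4$.

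By Lemma \ref{tracer}(b), setting $h_s$ to zero outside $\sqrt t\,W'$ changes the law of $g1_W$ by at most $Ce^{-cL^2}$. After rescaling, and on $\{Y\le3\eps\}$, we are left with a finite system of initial norm at most $9|W|\eps$, run for a time at least $1/2$. Restriction to $W$ cannot increase the number of islands, so Lemma \ref{dipole}(a) gives (a). Similarly (\ref{product}) gives $\iint_{W^2}q(y-x)\,dx\,dy\le C(|W|\eps)^2$. Taking $|W|=2L$ proves the first half of (d).

An island of length at least $L$ covers three consecutive points of the grid $(L/3)\Z$. Since $P[g(0)\ne0]\le2\eps$, Lemma \ref{mixing}(a) gives (b).

If $|g(0)|\ge2$, any window containing the origin has at least two islands. So (a) and H\"older's inequality give $E[|g(0)|;|g(0)|\ge2]\le C(L\eps)^{3/2}$, which implies (c). The second half of (d) follows from (c) and Lemma \ref{mixing}(a).
\qed

This leads to the discrete form of (\ref{ode}).

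\begin{Lemma}\label{rate}
Under (\ref{hyp}),
\[
p(t)-p(Rt)=K^{-1}p(t)^2\log R+O(L\eps^2).
\]
\end{Lemma}

\Proof
Put $T=R-1$. By (\ref{window}) it is enough to prove, for $|W|=R$ and $|W|=2R$, that
\begin{equation}\label{goal}
E\Lambda_T(g1_W)=|W|\big(K^{-1}p(t)^2\log R+O(L\eps^2)\big).
\end{equation}
Define a main kernel and an error kernel by
\[
\psi(r)=\frac{\gamma_{\sgn r}}{|r|}1_{\{L\le|r|\le\sqrt T\}},\qquad
\chi(r)=\min\Big(1,\frac{L^2}{r^2}\Big)+\min\Big(\frac1{\sqrt T},\frac{\sqrt T}{r^2}\Big).
\]
For $f=\psi,\chi$ put $B_f=\iint_{W^2}f(y-x)1_{\{g(x)>0>g(y)\}}\,dx\,dy$. We compare $\Lambda=\Lambda_T(g1_W)$ with $B_\psi$.

First, the event that $g1_W$ has at least three islands, or an island of length at least $L$, has probability at most $C(R\eps)^3$. Since $\Lambda\le\|g1_W\|$, H\"older's inequality bounds its contribution to $E\Lambda$ by $C|W|(R\eps)^{9/4}\le C|W|\eps^2$. Its contribution to $EB_\psi$ is also $O(|W|\eps^2)$, because $B_\psi\le C|W|\log R$.

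Off this event, $\Lambda$ and $B_\psi$ both vanish unless $g1_W=1_I-1_J$ as in Lemma \ref{two}, with $\ell,\ell'<L$. If $D<1$, then $B_\psi=0$ and $\Lambda\le1$. Cover $W$ by $O(|W|/L)$ overlapping subintervals of length $L$. Lemma \ref{sparse}(a) shows that this case has probability at most $C|W|L\eps^2$.

If $D\ge1$, we claim that for all $x\in I$ and $y\in J$, with $r=y-x$,
\[
|\Lambda/(\ell\ell')-\psi(r)|\le C\chi(r).
\]
Note that $D-2L\le|r|\le D$. For $D\le4L$ the left side is bounded, by (\ref{near}), and $\chi(r)\ge1/16$. For $D>4L$ we have $|r|\ge D/2>L$. The claim then follows from (\ref{near}) if $|r|\le\sqrt T$, and from (\ref{far}) otherwise. Integrating over $I\times J$ gives $|\Lambda-B_\psi|\le CB_\chi$.

Altogether $|E\Lambda-EB_\psi|\le C\,EB_\chi+C|W|L\eps^2$. Now $\chi\le2$ and $\int\chi\le CL$, so Lemma \ref{sparse}(d) gives $EB_\chi\le C|W|L\eps^2$. It also gives
\[
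EB_\psi=\big(p(t)^2+O(\eps^{9/4})\big)\int(|W|-|r|)\psi(r)\,dr.
\]
The integral equals $|W|(K^{-1}\log R+O(\log L))$. This proves (\ref{goal}).
\qed

The main term in Lemma \ref{rate} dominates when $p(t)$ is comparable with $p(s)$. We must therefore rule out polynomial decay.

\begin{Lemma}\label{slow}
The exponent $a=\liminf_{t\to\infty}\log(1/p(t))/\log t$ is zero. In particular $p(t)>0$ for all $t$.
\end{Lemma}

\Proof
We first show that $a\le1/4$. Fix a smooth, compactly supported $\varphi_0\not\equiv0$ and put $\varphi(x)=\varphi_0(x/\sqrt t)$. Let particle $i$ have charge $e_i$, path $X^i$ and lifetime $\tau_i$, and consider the martingale
\[
M_r=\int h_0\varphi\,dx-\sum_ie_i\int_0^{r\wedge\tau_i}\varphi(X^i)\,dX^i.
\]
By It\^o's formula,
\[
\int h_t\varphi\,dx=M_t-\frac12\sum_ie_i\int_0^{t\wedge\tau_i}\varphi'(X^i)\,d\langle X^i\rangle.
\]
Thus $E|M_t|\le C\sqrt t\,p(t)+C\int_0^t\rho(r)\,dr$. By (\ref{rhobound}), $\rho(r)\le Cp(r/2)/\sqrt r$. So $a>1/4$ would give $E|M_1-M_0|\le2E|M_t|=o(t^{1/4})$.

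On the other hand, the ergodic theorem shows that $t^{-1/2}\langle M\rangle_1$ converges to a positive constant. Writing $M$ as a time changed Brownian motion, we see that $t^{-1/4}(M_1-M_0)$ has a non-degenerate Gaussian limit. Hence $a\le1/4$.

Next use (\ref{window}) with $T=1$ and, in this proof only, $R=\log t$. Put $W=[0,2R)$ and $n=n(g1_W)$. The loss vanishes if $n\le1$, so $\Lambda_1(g1_W)\le|W|\,n(n-1)$.

For $1\le s\le t/2$, let $Y$ be the average of $|h_s|$ over $\sqrt t\,[-R,3R)$. Setting $h_s$ to zero outside this interval changes the law of $g1_W$ by at most $Ce^{-cR^2}$. Apply Lemma \ref{dipole}(a) to the modified system, and H\"older's inequality on the event that the coupling fails. This gives $E\Lambda_1(g1_W)\le CR^3EY^2+CRe^{-cR^2}$. By Lemma \ref{mixing}(b),
\[
p(t)-p(2t)\le C(\log t)^2\Big(p(s)^2+p(s)^{1/2}\sqrt{s/t}\Big)+Ct^{-1}.
\]

Suppose that $0<a\le1/4$ and take $s=t^{0.55}$. The two terms in the bracket are at most $t^{-1.1a+o(1)}$ and $t^{-0.275a-0.225+o(1)}$. Since $0.225\ge0.9a$, the right side is at most $t^{-1.1a+o(1)}$. Summing over the times $2^jt$, and using $p\to0$, we find $a\ge1.1a$. This is a contradiction.
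\qed

It remains to solve the recursion in Lemma \ref{rate}. Put
\[
f(\tau)=p(e^\tau),\qquad\lambda(\tau)=\log(1/f(\tau)),\qquad\tau^*=\tau+12\lambda(\tau).
\]
Call $\tau$ \emph{good} if $\lambda(\tau^*)\le\frac32\lambda(\tau)$.

There are arbitrarily large good $\tau$. Otherwise, along an orbit $\tau_{j+1}=\tau_j^*$ with $\tau_0$ large, we would have $\lambda(\tau_{j+1})-\lambda(\tau_j)\ge(\tau_{j+1}-\tau_j)/24$. Then $\lambda(\tau)\ge(\tau-\tau_0)/36$ for all $\tau\ge\tau_0$, contrary to Lemma \ref{slow}.

Let $\tau$ be large and good. With $\eps=f(\tau)$, hypothesis (\ref{hyp}) holds whenever $\log t\ge\tau^*$. Each application of Lemma \ref{rate} advances $\log t$ by $\lambda(\tau)/10$, and $\tau^{**}-\tau^*\le18\lambda(\tau)$. So $180$ applications give
\[
f(\tau^*)-f(\tau^{**})\le C\lambda(\tau)\eps^2\le C\lambda(\tau)\eps^{1/2}f(\tau^*).
\]
Thus $f(\tau^{**})/f(\tau^*)$ is close to one, and $\tau^*$ is good as well.

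Along the orbit of a large good point we therefore have $f(\tau_{j+1})/f(\tau_j)\to1$. For large $j$ and $\tau\in[\tau_j,\tau_{j+1}]$ it follows that $\tau-12\lambda(\tau)\ge\tau_{j-2}$, and so $f(\tau-12\lambda(\tau))\le2f(\tau)$.

Hence (\ref{hyp}) holds for every large $t$ with $\eps=2p(t)$. Since $L=o(\log R)$, Lemma \ref{rate} now says that $p(Rt)\sim p(t)$ and
\[
\frac1{p(Rt)}-\frac1{p(t)}=\frac{\log R}K\,(1+o(1)).
\]
Iterate this, and interpolate using the monotonicity of $p$. The result is $p(t)\sim K/\log t$, which completes the proof of Theorem \ref{T3}.

\subsection{Proof of Theorem \ref{T2}, the limiting point processes}\label{s3.3}

\noindent\textbf{The Pfaffian limit. }
Let $\alpha=\beta=1$. We use three facts about single species annihilating Brownian motions. Write $E^A_{(x_i)}$ for such a system started at $x_1<\dots<x_{2n}$, and $(X^i_u:i\in I_u)$ for its survivors at time $u$.

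First, if the particles of a single species system are the sign changes of $S_u:\R\to\{\pm1\}$, then by the duality in \cite[sections 2.2 and 2.3]{TZ},
\begin{equation}\label{duality}
E\Big[\prod_{i=1}^{2n}S_u(x_i)\,\Big|\,S_0\Big]=E^A_{(x_i)}\prod_{i\in I_u}S_0(X_u^i).
\end{equation}
Second, \cite[Theorem 3]{TZ} with a constant test function gives
\begin{equation}\label{pf}
E^A_{(x_i)}(1-2\vartheta)^{|I_1|}=\Pf\big(G(x_j-x_i):i<j\big).
\end{equation}
Third, this Pfaffian is the expectation of $(-1)^{\xi_\vartheta((x_1,x_2)\cup\dots\cup(x_{2n-1},x_{2n}))}$, and such parity expectations determine the law of a simple point process \cite{TZ,TZ2}. The intensity of $\xi_\vartheta$ is $2\vartheta(1-\vartheta)/\sqrt\pi$.

Fix $s$ and start a second system at time $s$ from $\tilde h_s=1_{\{h_s\ge1\}}$. By Theorem \ref{T3}(i) with $k=0$ and $k=1$, the distance $\delta_s=E|h_s(0)-\tilde h_s(0)|$ tends to zero. In particular $\vartheta_s=E\tilde h_s(0)\to\vartheta$. By Lemma \ref{tracer}(b), for $t\ge2s$ the laws of $h_t$ and $\tilde h_t$ on $[-M\sqrt t,M\sqrt t]$ differ by at most $C_M\delta_s$. Their densities differ by at most $C\delta_s/\sqrt t$.

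The charges of $\tilde h$ alternate, so every meeting is an annihilation. Thus (\ref{duality}) applies to $S_u=(-1)^{\tilde h_{s+u}}$. Taking $n=1$ and $x_2\downarrow x_1$, and then using the ergodic theorem, we find that the density of $\tilde h_{s+u}$ is
\[
\int_0^\infty P[S_0(0)\ne S_0(y)]\,\frac{ye^{-y^2/4u}}{2\sqrt\pi\,u^{3/2}}\,dy\sim\frac{2\vartheta_s(1-\vartheta_s)}{\sqrt{\pi u}}.
\]
The ergodic theorem also shows that $S_0(\sqrt u\,\cdot)\to1-2\vartheta_s$ in the weak-$*$ topology, almost surely. The survivors in (\ref{duality}) have absolutely continuous laws. So $E\prod_iS_u(x_i\sqrt u)$ converges to (\ref{pf}), with $\vartheta_s$ in place of $\vartheta$.

Letting $s\to\infty$, we conclude that the intensity and the parity expectations of the rescaled $N_t$ converge to those of $\xi_\vartheta$. The rescaled processes are tight. Let $\xi$ be a limit point. It is stationary, so it has no fixed atoms and its parity expectations are (\ref{pf}). Reducing its multiplicities modulo two therefore produces a copy of $\xi_\vartheta$. By Fatou's lemma the intensity of $\xi$ is at most that of $\xi_\vartheta$, so the reduction removes nothing. This proves (i).

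\medskip\noindent\textbf{The Poisson limit. }
Let $\vartheta=0$ and call the final time $t'$. Put $\eps=2K/\log t'$, define $L,R$ from $\eps$ as before, and set $t=t'/R$. By Theorem \ref{T3}(ii), hypothesis (\ref{hyp}) holds for large $t'$, and $p(t)\sim K/\log t'$.

Measure space in units of $\sqrt t$ and tile the line by translates of $W=[0,R)$. The \emph{core} of $W$ is $[R^{2/3},R-R^{2/3}]$. Call the tile \emph{occupied} if at time $t'$ the height on its core is $\pm1_I$, for an interval $I$ in the interior of the core. Its mark is then $(\pm,|I|/\sqrt R)$.

By Lemma \ref{tracer}(b) we may compute the probabilities of such events by starting from $g1_W$ at time $t$, with error $Ce^{-cR^{1/3}}$. Let $\Omega_\pm$ be the event that $g1_W$ is a single island of sign $\pm$ and length $\ell<L$, at distance at least $2R^{2/3}$ from the ends of $W$. Lemma \ref{sparse}(a)--(c) gives
\[
E[\ell;\Omega_\pm]\ge(R-5R^{2/3})P[\pm g(0)>0]-CR(R\eps)^2=(1+o(1))Rp(t).
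\]

The length of this island evolves for a time $R-1$ as a Brownian motion of variance $2$ killed at zero. Let $\mathcal R(dy)=\frac y2e^{-y^2/4}dy$, and fix an interval $J\subseteq(0,\infty)$. By the reflection principle, the final length lies in $\sqrt R\,J$ with probability $(1+o(1))\ell\,\mathcal R(J)/\sqrt{\pi R}$, uniformly in $\ell<L$. The ends of the island leave the core with probability at most $Ce^{-cR^{1/3}}$. Therefore
\begin{equation}\label{occupied}
P[W\mbox{ is occupied with mark in }\{\pm\}\times J]\ge(1+o(1))\,p(t)\sqrt{R/\pi}\;\mathcal R(J).
\end{equation}

By (\ref{rhobound}), the expected number of particles in the tile at time $t'$ is at most $(4+o(1))p(t)\sqrt{R/\pi}$. There are two signs, and an occupied core holds two particles. So the lower bounds (\ref{occupied}) exhaust this upper bound. They are therefore asymptotic equalities, and
\begin{equation}\label{rhofinal}
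\rho(t')\sim\frac{4p(t)}{\sqrt{\pi t'}}\sim\frac{4K}{\sqrt{\pi t'}\log t'}.
\end{equation}
Moreover the particles outside the cores of occupied tiles have density $o(\rho(t'))$.

On the scale $\sqrt{t'}\log t'$ a tile has length $\sqrt R/\log t'\to0$. The probability that it is occupied is asymptotic to $2K/\sqrt\pi$ times this length. A bounded interval meets $O(\log t')$ tiles, and their cores are $2R^{1/6}\sqrt{t'}$ apart in the original units. By Lemma \ref{mixing}(a) their patterns can be replaced by independent ones with error $o(1)$. The Poisson limit theorem for independent rare events now proves (ii).

\subsection{Proof of Theorem \ref{T1}, the three decay laws}\label{s3.4}

Part (iii) is (\ref{rhofinal}), together with section \ref{s4.3}. The exact asymptotic in (ii) is the convergence of intensities in Theorem \ref{T2}(i).

For general $\alpha,\beta$ the upper bound in (ii) is (\ref{rhobound}). For the lower bound, Theorem \ref{T3}(i) and Lemma \ref{mixing}(a) give, for a large fixed $L$ and all large $t$,
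\[
L\sqrt t\,\rho(t)\ge P[h_t(0)\ne h_t(L\sqrt t)]\ge\vartheta(1-\vartheta).
\]

For (i), choose $h_0(0)=0$. By (H), $E|h_0(y)-h_0(x)|\le C(1+|y-x|)^{1/2}$. Apply Lemma \ref{tracer} with $W=[x,x+\sqrt t]$, comparing $h_0$ with the constant function $h_0(x)$. For $t\ge1$ we have $E\Delta\le Ct^{3/4}$. Part (b) gives $\rho(t)\le Ct^{-1/4}$.

Part (a) gives $E|\bar h(x)-h_0(x)|\le Ct^{1/4}$, where $\bar h(x)$ is the average of $h_t$ over $W$. Since $\sigma>0$, the central limit theorem gives $E|h_0(y)|\ge c\sqrt y$ for large $y$. Hence
\[
(M+1)\sqrt t\,\rho(t)\ge E|\bar h(M\sqrt t)-\bar h(0)|\ge(c\sqrt M-2C)\,t^{1/4}.
\]
Taking $M$ large completes the proof.

\medskip\noindent\textbf{Remark. }
When $\vartheta\ne0$ and $\alpha\ne\beta$, the comparison with $\tilde h$ still shows that the charges eventually alternate on the diffusive scale. The duality (\ref{duality}) is no longer available, and we have not identified a limit in that case.

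\section{Appendix}\label{s4}

\subsection{Details for section \ref{s2.1}}\label{s4.1}

Suppose that $N_0([-m,m])=O(m)$, and attach a free Brownian path on $[0,t]$ to each particle. Let $e^{-f_i(z)}$ be the probability that path $i$ avoids $z$. The function $f_i$ has a logarithmic singularity at the starting point and Gaussian tails. So $\int_m^{2m}\sum_if_i(z)\,dz=O(m)$, and some $z_m\in[m,2m]$ is avoided by every path with probability at least $c$.

By Kolmogorov's zero--one law, infinitely many of the $z_m$ are avoided, and the same holds on the left. These points cut the system into finite groups of particles, within which the annihilations are well defined. This constructs the process, and the Markov property follows from that of the paths.

The system started from $h_01_{[-m,m)}$ can use the same paths, with $O(m)$ extra paths started at $\pm m$. The expected number of extra paths that reach $[-m/2,m/2]$ tends to zero. So the two systems agree on a bounded set $W$ with probability tending to one. Both $N_t(W)$ and $\sup_W|h_t-h_0|$ are bounded by the number of paths that visit $W$. This gives convergence in $L^1$.

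\subsection{Details on the stationary height}\label{s4.2}

The link between bounded charge fluctuations and a stationary height is classical, see \cite{AGL}. We use Gordin's martingale decomposition, working before the translation by $U$.

Let $Q_n=\mu_0((0,n])$, let $\mathcal G_n$ be generated by the particles in $(-\infty,n]$, and put $Z_n=-E[\mu_0((n,n+r_0])\,|\,\mathcal G_n]$. The sequence $Z_n$ is stationary and in $L^4$. By (H), $Q_n-Z_n+Z_0$ is a martingale with stationary increments, and its variance must be $\sigma^2n$.

If $\sigma=0$ then $Q_n=Z_n-Z_0$. The fractional part of $Z_n$ is then invariant, so by ergodicity it is constant. Subtracting a constant from $Z_n$ gives integers $h_0(n)$, and these extend to a height function with the required invariance and a fourth moment. By ergodicity, two such functions of $\mu_0$ differ by a deterministic integer.

By construction $h_0(n)$ depends only on the particles in $(-\infty,n]$. The ergodic theorem gives
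\[
h_0(n)=Eh_0(0)-\lim_{k\to\infty}\frac1k\sum_{j=1}^k\mu_0((n,n+j]),
\]
so it is also determined by the particles in $(n,\infty)$. Hence $h_0$ has a finite range of dependence.

\subsection{Details for section \ref{s3.1}: the value of $K$}\label{s4.3}

Let $\alpha=\beta=1$ and write $K_0$ for the integral in (\ref{Kvalue}). In the notation of Lemma \ref{two}, the vector $\mathbf r=(X,Y,Z)=(x/\sqrt2,y/\sqrt2,z)$ is a standard Brownian motion. The closed pyramid is $\sqrt2Z\ge|X|+|Y|$.

Use the stereographic coordinate $w=(X+iY)/(|\mathbf r|+Z)$, so that $\mathbf r$ is proportional to $(2\,\mathrm{Re}\,w,\,2\,\mathrm{Im}\,w,\,1-|w|^2)$. On the pyramid $|w|\le w_0=(2-\sqrt3)^{1/2}$, with equality only on its four edges. Define
\[
\Gamma(w)=\mathrm{Im}\int_0^w\frac{\Theta(\zeta)\,d\zeta}{\sqrt{1-14\zeta^4+\zeta^8}},\qquad
\Theta(\zeta)=\big(1-\zeta^2,\ i(1+\zeta^2),\ -2\zeta\big).
\]
These are the classical Weierstrass data of Schwarz's surfaces \cite{N}. The polynomial under the root has simple zeros, none in $|\zeta|<w_0$. So $\Gamma$ is harmonic in this disc and continuous on its closure.

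Put $V=\mathbf r\cdot\Gamma(w)$. Since $\mathbf r\cdot\Theta(w)=0$, we have $\nabla V=\Gamma(w)$. The components of $\Gamma(w)$ are harmonic on the sphere and homogeneous of degree zero, hence harmonic in $\R^3$. So the Laplacian of $V$ is constant. It is also homogeneous of degree $-1$, and therefore zero.

If $Y=0$ then $w$ is real and $\Gamma_1=\Gamma_3=0$. If $X=0$ then $w$ is imaginary and $\Gamma_2=\Gamma_3=0$. In both cases $V=0$. As $\nabla V$ is bounded, $|V|\le C\min(x,y)$ for $x,y\ge0$.

Let $\mathbf n=(2^{-1/2},2^{-1/2},-1)$, so that $\partial_b-\partial_{b'}=\mathbf n\cdot\nabla$. The face $b=b'$ is $\{\mathbf n\cdot\mathbf r=0,\ X,Y>0\}$. Its image is the arc from $w_0$ to $iw_0$ given by $w=e^{i\pi/4}(\eta-1)$ with $|\eta|=\sqrt2$. On this arc $S=\eta+2/\eta$ is real, and direct expansion gives
\[
\mathbf n\cdot\Theta(w)\,dw=\eta^2(4-S)\,\frac{i\,d\eta}\eta,\qquad
1-14w^4+w^8=\eta^4(S^4-8S^3+20S^2-8S-20).
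\]
The quartic in $S$ does not vanish on the open arc and is positive at its midpoint $\eta=\sqrt2$. Also $i\,d\eta/\eta$ is real. So the form $\mathbf n\cdot\Theta\,dw/\sqrt{1-14w^4+w^8}$ is real along the arc, and $\mathbf n\cdot\nabla V$ is constant on the face.

Evaluating at $w_0$, and substituting $\zeta^{-1}-\zeta=\sqrt2/\cos\phi$, we find that the constant is
\[
\frac1{\sqrt2}\int_0^{w_0}\frac{(1+\zeta^2)\,d\zeta}{\sqrt{1-14\zeta^4+\zeta^8}}
=\frac1{\sqrt2}\int_0^{\pi/2}\frac{d\phi}{\sqrt{8-6\sin^2\phi}}=\frac{K_0}4.
\]

Put $\tilde u=4V/K_0$. Regard it as a function of the height, equal to zero once an annihilation has occurred. For $b\le b'$ we have $\|h^+\|=b-a$, so $\|h^+\|-\tilde u$ has zero normal derivative on $b=b'$. It is symmetric in $b$ and $b'$, so by even reflection it is harmonic across this face. Hence $\|h_t^+\|-\tilde u(h_t)$ is a martingale, and
\[
\Lambda_T(h)=\tilde u(h)-E_h\tilde u(h_T).
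\]
The last term tends to zero by the argument for (\ref{tail}). Thus $u=\tilde u$.

Near the axis, $\partial_XV=\Gamma_1=\mathrm{Im}\,w+O(|w|^3)$. So $\partial_X\partial_YV=1/2$ at $(0,0,1)$, and $\partial_x\partial_yu=1/K_0$ there. Therefore $\gamma_+=\gamma_-=1/K_0$, and $K=K_0$.

\end{document}
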